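\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Crys}{Crys}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ssl}{\mathfrak{sl}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title{Fusion Rules Determine Quantum Groups and Crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

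\begin{abstract}
We classify the semisimple monoidal categories with the tensor product multiplicities of a
simple Lie algebra $\fg$, in every Lie type and with no assumption on duals, braidings or
positivity. Such a category is either the module category of a multiparameter quantum group
of $\fg$, or a $3$-cocycle twist of the category of Kashiwara's crystals. In particular, the
Kazhdan--Wenzl theorem on the fusion rules of $\ssl_n$ holds for all $\fg$, and twisted
crystals are the only categories with these fusion rules that fail to be rigid.
\end{abstract}

\maketitle
\tableofcontents


\section{Introduction}

\subsection{Summary}
\

Let $\fg$ be a complex simple Lie algebra with weight lattice $P$, root lattice $Q$, and set
of dominant weights $P^+$. Its irreducible finite dimensional modules multiply according to
the \emph{fusion rules}
\begin{equation}\label{eq:fusion}
  V_\lambda\otimes V_\nu\simeq\bigoplus_{\kappa\in P^+}V_\kappa^{\oplus N_{\lambda\nu}^\kappa}.
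\end{equation}
The same rules hold for the quantum group $U_q(\fg)$ when $q$ is not a root of unity. They also
hold for its multiparameter versions, such as the algebras $U_{r,s}(\fg)$ whose orthogonal
bases were constructed by Martin and Tsymbaliuk~\cite{MT}. It is natural to ask whether this
exhausts the possible deformations. More precisely, which semisimple monoidal categories
satisfy~\eqref{eq:fusion}? We call them \emph{categories of type~$\fg$}.

For $\fg=\ssl_n$, Kazhdan and Wenzl~\cite{KW} proved that a \emph{rigid} category of type $\fg$
has the form $\Rep_q(\fg)^\phi$. This is the category of $U_q(\fg)$-modules, with its associator
multiplied by a $3$-cocycle $\phi$ on $P/Q$. Analogous results were obtained for orthogonal and
symplectic groups in the presence of a braiding~\cite{TW,Co}, and in type $G_2$ for trivalent
or ribbon categories~\cite{MPS,MW}. These proofs analyze the tensor powers of one small
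representation. The case of general $\fg$ is singled out in~\cite{NY2} as a main open
question in the classification of compact quantum groups of Lie type, and it is remarked there
that it is unclear whether rigidity is automatic. In fact it is not. The linearized category
of crystals $\Crys(\fg)$ is of type $\fg$ and is not rigid, see~\cite[\S3.1]{EP}, and
see~\cite{AS,AHT} for its presentations.

Our main result is Theorem~\ref{thm:main}. It assumes nothing beyond~\eqref{eq:fusion}, and
its key part reads:

\begin{theorem*}
For a category $\cC$ of type $\fg$, exactly one of the following holds:
\begin{enumerate}
\item $\cC\simeq\Rep_q(\fg)^\phi$, where $q=1$ or $q\in\BC^\times$ is not a root of unity, and
      $\phi\in Z^3(P/Q,\BC^\times)$;
\item $\cC$ is a $3$-cocycle twist of $\Crys(\fg)$, in the sense of Definition~\ref{def:crystal}.
\end{enumerate}
\end{theorem*}

Thus the numbers $N_{\lambda\nu}^\kappa$ and the pentagon axiom already determine both the
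quantum group and the combinatorics of its crystals. In case (2), no simple object other than
the unit has a dual. This gives the Kazhdan--Wenzl theorem in all Lie types, as well as a
description of all cosemisimple Hopf algebras with the fusion rules of $\fg$, see
Corollaries~\ref{cor:KW} and~\ref{cor:Hopf}.

The proof is uniform in $\fg$. We say that a summand $V_{\lambda+\nu-\beta}$
of~\eqref{eq:fusion} has \emph{depth} $\beta$, and we solve the pentagon equation by induction
on the depth. In depth $\alpha_i$ there is a numerical invariant $z_i$. If $z_i\neq0$, then two
parameters $r,s$ appear as the roots of a quadratic equation, and the associator is expressed
through the $(r,s)$-integers. From it we build operators obeying the relations of a
multiparameter quantum group. These operators show that the $z_i$ are either all zero or all
nonzero. In each of the two cases, a separate induction recovers the associator in all depths.

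Several ideas are borrowed. Generators of a quantum group were built from the morphisms
$V_{\lambda+\nu-\alpha_i}\to V_\lambda\otimes V_\nu$ by Kazhdan and Lusztig~\cite{KL} in the
case of Drinfeld's category, see also~\cite{NT}. The maps $J_\lambda$ of
Section~\ref{sec:quantum} are the fusion operators of~\cite{EV}. Proposition~\ref{prop:twist}
is a variant of the twisting in~\cite{NY1}. The induction of Section~\ref{sec:crystal} is in
the spirit of Kashiwara's grand loop~\cite{K1} and of Joseph's uniqueness theorem for closed
families of crystals~\cite[\S6.4]{Jo}, although here neither bases nor crystal operators are
given in advance.

We do not treat the truncated fusion rules at roots of unity, and we do not compute the
cohomology group formed by the twists in case (2).

\subsection{Outline}
\

\begin{itemize}[leftmargin=0.5cm]
\item In Section~\ref{sec:notation}, we fix the notation and describe the two families of
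      examples.
\item In Section~\ref{sec:depth-one}, we introduce the invariants $z_i$ and compute the
      associator in depth $\alpha_i$, see Proposition~\ref{prop:normal-form}.
\item In Section~\ref{sec:chevalley}, we construct the operators $E_i,F_i$ and prove that the
      $z_i$ vanish simultaneously, see Theorem~\ref{thm:dichotomy}.
\item In Section~\ref{sec:quantum}, we treat the case $z_i\ne0$, see Theorem~\ref{thm:quantum}.
\item In Section~\ref{sec:crystal}, we treat the case $z_i=0$, see Theorem~\ref{thm:crystal}.
\item In Section~\ref{sec:main}, we deduce the classification and its corollaries.
\end{itemize}


\section{Notations and Definitions}\label{sec:notation}

In this Section, we set up a calculus of multiplicity spaces, and recall what we need about
quantum groups and crystals.

\subsection{Categories of type $\fg$}
\

Let $\{\alpha_i\}_{i\in I}$ and $\{\varpi_i\}_{i\in I}$ be the simple roots and the fundamental
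weights, and write $\mu=\sum_i\mu_i\varpi_i$ for $\mu\in P$. The letters
$a,b,c,d,\kappa,\lambda,\nu$ denote dominant weights. We set $\supp a=\{i\,|\,a_i>0\}$ and call
$a$ \textbf{regular} if $\supp a=I$. A weight is \textbf{large} if all its coordinates exceed a
bound that depends only on the depths and objects fixed beforehand. The letters
$\beta,\gamma,\delta,\rho,\zeta,\eta$ denote elements of $Q^+=\sum_i\BZ_{\ge0}\alpha_i$, with
its usual partial order, and $\supp\beta$ is the set of those $i$ for which $\alpha_i$ occurs in
$\beta$. We write $x\sim y$ if $x\in\BC^\times y$.

\begin{definition}
A \textbf{category of type $\fg$} is a semisimple $\BC$-linear monoidal category $\cC$ whose
simple objects $\{V_\lambda\}_{\lambda\in P^+}$ satisfy $\End(V_\lambda)=\BC$ and
\eqref{eq:fusion}, with $V_0$ the unit object.
\end{definition}

We suppress associativity constraints, and set $V_\mu=0$ for $\mu\notin P^+$. Reversing the
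arrows of $\cC$ gives a category $\cC^{\op}$ of type $\fg$, and so does reversing the tensor
product. Set
\[
  H^\beta_{a,b}=\Hom(V_{a+b-\beta},V_a\otimes V_b),
\]
and likewise for any number of factors. Its elements are \textbf{vectors of depth} $\beta$.
Morphisms in the opposite direction form the dual space, and are called \textbf{covectors}.
The summand $V_{a+b}\subset V_a\otimes V_b$ is the \textbf{Cartan summand}. We fix a nonzero
$\iota=\iota_{a,b}\in H^0_{a,b}$, and let $p=p_{a,b}$ be the covector with $p\iota=1$.
There are two decompositions
\begin{equation}\label{eq:two-decomp}
  \bigoplus_\gamma H^\gamma_{a,b}\otimes H^{\beta-\gamma}_{a+b-\gamma,c}
  \;=\;H^\beta_{a,b,c}\;=\;
  \bigoplus_\delta H^\delta_{b,c}\otimes H^{\beta-\delta}_{a,b+c-\delta},
\end{equation}
given by the \textbf{left vectors} $(f\otimes1)g$ and the \textbf{right vectors}
$(1\otimes f)g$, respectively.

For $V\in\cC$ and $\mu\in P$, set $\Omega_\lambda(V)_\mu=\Hom(V_{\lambda+\mu},V\otimes V_\lambda)$.
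Thus $H^\beta_{a,b}=\Omega_b(V_a)_{a-\beta}$. By a classical property of~\eqref{eq:fusion},
\begin{equation}\label{eq:bound}
  \dim\Omega_\lambda(V)_\mu\le
  \text{the multiplicity of the weight $\mu$ in the $\fg$-module corresponding to $V$},
\end{equation}
with equality for large $\lambda$. For $g\in H^\beta_{\lambda+\mu,\nu}$ and
$m\in(H^\gamma_{\lambda,\nu})^*$, we define
\[
  O_{g,m}\colon\Omega_\lambda(V)_\mu\longrightarrow\Omega_{\lambda+\nu-\gamma}(V)_{\mu-\beta+\gamma},
  \qquad O_{g,m}(f)=(1\otimes m)(f\otimes1)g .
\]
We abbreviate $f\cdot g=O_{g,p}(f)$ and $T_\nu=O_{\iota,p}$. For covectors, we set dually
$m_1\cdot m_2=m_2(m_1\otimes1)(1\otimes\iota)$. Suppose that $O_{g_1,m_1}$ has $\nu=b$ and
$O_{g_2,m_2}$ has $\nu=c$. Decomposing the identity of $V_b\otimes V_c$, we get
\begin{equation}\label{eq:composition}
  O_{g_2,m_2}O_{g_1,m_1}=O_{g_1\cdot g_2,\,m_1\cdot m_2}+
  \sum_{\delta>0}\sum_h O_{(1\otimes h^*)(g_1\otimes1)g_2,\ m_2(m_1\otimes1)(1\otimes h)},
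\end{equation}
where $h,h^*$ run over dual bases of $H^\delta_{b,c}$ and $(H^\delta_{b,c})^*$. A term can be
nonzero only if $\delta$ is at most the depth of $g_1\cdot g_2$ and at most that of
$m_1\cdot m_2$.

\subsection{Multiparameter quantum groups}
\

For $n\in\BZ$, let $[n]_{r,s}=(r^n-s^n)/(r-s)$, with $[n]_{r,r}=nr^{n-1}$. An
\textbf{$i$-pair} consists of two characters $\chi_i,\chi_i'\colon P\to\BC^\times$ which agree on
$\varpi_j$ for all $j\ne i$, and such that, with $r_i=\chi_i(\varpi_i)$ and
$s_i=\chi'_i(\varpi_i)$, the ratio $t_i=r_i/s_i$ is either $1$ or not a root of unity. Set
\[
  \psi_i=\chi_i\chi_i',\qquad [\mu]_i=\chi_i(\mu-\mu_i\varpi_i)\,[\mu_i]_{r_i,s_i}.
\]
Both are unchanged if $\chi_i$ and $\chi_i'$ are swapped, and $[\mu]_i\neq0$ if and only if
$\mu_i\ne0$. For $r_i\ne s_i$, we have $[\mu]_i=(\chi_i(\mu)-\chi'_i(\mu))/(r_i-s_i)$. This
implies the following identities for all $a,b,c\in P$, in which the index $i$ is omitted:
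\begin{align}
  &[a+b]=[a]\chi(b)+\chi'(a)[b], \label{eq:id1}\\
  &[a+b][b+c]=[a+b+c][b]+\psi(b)[a][c], \label{eq:id2}\\
  &[a]-(\chi(b)+\chi'(b))[a-b]+\psi(b)[a-2b]=0. \label{eq:id3}
\end{align}
A family $\chi=(\chi_i,\chi_i')_{i\in I}$ of $i$-pairs is \textbf{compatible} if
\begin{equation}\label{eq:compatible}
  \chi_i(\alpha_i)=t_i\qquad\text{and}\qquad\chi_i(\alpha_j)\chi_j'(\alpha_i)=1\quad\text{for } i\ne j.
\end{equation}
For such $\chi$, let $\cM(\chi)$ be the category of finite dimensional $P$-graded spaces with
operators $E_i,F_i$ of degrees $\alpha_i,-\alpha_i$ such that
\begin{equation}\label{eq:EF}
  E_iF_j-F_jE_i=\delta_{ij}[\mu]_i\qquad\text{on the weight $\mu$ subspace.}
\end{equation}
On a tensor product, $E_i$ acts as $1\otimes E_i+E_i\otimes\chi_i$, and $F_i$ acts as
$F_i\otimes1+\chi'_i\otimes F_i$. Up to normalizations and the order of the tensor factors,
$\chi_i,\chi'_i$ play the role of the Cartan generators $\omega_i,\omega'_i$ of~\cite{MT}.

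Let $q=1$, or let $q\in\BC^\times$ not be a root of unity. Set $q_i=q^{(\alpha_i,\alpha_i)/2}$,
where short roots have square length $2$. For $\chi_i(\mu)=q_i^{\mu_i}=\chi'_i(\mu)^{-1}$, we
obtain the category $\Rep_q(\fg)$ of finite dimensional type~$1$ modules over $U_q(\fg)$.
Indeed, the Serre relations follow from $U_{q_i}(\ssl_2)$-theory applied to the adjoint action
on the linear endomorphisms of a module. It is standard that $\Rep_q(\fg)$ is rigid and
semisimple, and that its simple objects are the highest weight modules $L(a)$, $a\in P^+$,
whose characters are given by Weyl's formula~\cite{APW,Ja}.

\begin{prop}\label{prop:twist}
If $\chi$ is compatible, then there is a monoidal equivalence $\cM(\chi)\simeq\Rep_q(\fg)^\phi$
that preserves weight spaces, for some $q$ with $t_i=q_i^2$ and some
$\phi\in Z^3(P/Q,\BC^\times)$.
\end{prop}

\begin{proof}
By~\eqref{eq:compatible}, the number $t_i^{(\alpha_j)_i}=\chi_i(\alpha_j)\chi_j(\alpha_i)$ is
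symmetric in $i,j$. For adjacent $i,j$, one of $(\alpha_j)_i,(\alpha_i)_j$ equals $-1$. Hence
$t_i=q_i^2$ for some $q$ as above. The characters
$\theta_i(\mu)=\chi_i(\mu)q_i^{-\mu_i}=\chi'_i(\mu)q_i^{\mu_i}$ satisfy $\theta_i(\alpha_i)=1$
and $\theta_i(\alpha_j)\theta_j(\alpha_i)=1$.

Choose characters $\mathsf u_i$ of $P$ with $\mathsf u_i(\alpha_j)=\theta_i(\alpha_j)$ for $i<j$
and $\mathsf u_i(\alpha_j)=1$ for $i\ge j$. Set $\mathsf v_i=\theta_i/\mathsf u_i$. Then
$\mathsf u_i(\alpha_j)\mathsf v_j(\alpha_i)=1$ for all $i,j$. Therefore, replacing $E_i,F_i$ by
$E_i\mathsf u_i,\ \theta_i(\varpi_i)^{-1}F_i\mathsf v_i$ identifies $\Rep_q(\fg)$ with
$\cM(\chi)$ as a linear category. For the same reason, there is a function
$K\colon P\times P\to\BC^\times$ with
\[
  K(\mu,\mu'+\alpha_i)=\mathsf u_i(\mu)K(\mu,\mu'),\qquad
  K(\mu-\alpha_i,\mu')=\mathsf v_i(\mu')K(\mu,\mu').
\]
These equalities say that multiplication by $K$ intertwines the two tensor products. They also
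show that the coboundary of $K$ is $Q$-periodic in each variable, so it descends to $P/Q$.
\end{proof}

\subsection{Crystals}
\

We follow the conventions of~\cite{K2}. Let $B(a)$ be the crystal of $L(a)$, with highest
element $u_a$. Recall that $B(a)$ is identified with
$\{u\in B(\infty)\,|\,\varepsilon_i^*(u)\le a_i\ \forall i\}$ by matching the nonzero monomials
in the operators $\tilde f_i$. The objects of $\Crys(\fg)$ are the finite disjoint unions of the
$B(a)$, and its morphisms are the linear combinations of isomorphisms between connected
components. In this category, $H^\beta_{a,b}$ has a basis indexed by the highest weight
elements $u_a\otimes u$ of $B(a)\otimes B(b)$, that is, by
\[
  B^\beta_{a,b}=\big\{u\in B(\infty)_{-\beta}\,\big|\,
  \varepsilon_i(u)\le a_i,\ \varepsilon^*_i(u)\le b_i\ \ \forall i\big\}.
\]
The resulting left and right bases of~\eqref{eq:two-decomp} are both indexed by the highest
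weight elements of $B(a)\otimes B(b)\otimes B(c)$ of depth $\beta$, and they coincide.

\begin{definition}\label{def:crystal}
A category of type $\fg$ is a \textbf{twist of $\Crys(\fg)$} if its spaces $H^\beta_{a,b}$ have
bases indexed by $B^\beta_{a,b}$ such that any left and right basis vectors with the same index
are proportional.
\end{definition}

The proportionality constants form a $\BC^\times$-valued function on the highest weight
elements of triple products. The pentagon axiom is the five-term cocycle identity for this
function. The category is obtained from $\Crys(\fg)$ by multiplying the associator by this
cocycle, and every such cocycle occurs.

We call a basis vector \textbf{trivial} if its depth is $0$.

\begin{lemma}\label{lem:split}
Let $g$ be a basis vector of $\Crys(\fg)$ of depth $\gamma$ and index $u$.
\begin{enumerate}
\item If $g\in H^\gamma_{a,b+c}$, write $(1\otimes\iota_{b,c})g=(g_1\otimes1)g_2$. Then $g_1$ is
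  trivial if and only if $\supp\gamma\cap\supp b=\emptyset$. Also, $g_2$ is trivial if and only
  if $\varepsilon_i^*(u)\le b_i$ for all $i$, and then $g_1$ has index $u$.
\item If $g\in H^\gamma_{a+b,c}$, write $(\iota_{a,b}\otimes1)g=(1\otimes g^1)g^2$. Then $g^1$ is
  trivial if and only if $\supp\gamma\cap\supp b=\emptyset$. Also, $g^2$ is trivial if and only
  if $\varepsilon_i(u)\le b_i$ for all $i$, and then $g^1$ has index $u$.
\item If $g\in H^\gamma_{a,d}$ is nontrivial, then $\supp\gamma$ meets both $\supp a$ and $\supp d$.
\item Let $g\in H^\gamma_{a,d}$ with $\hgt(\gamma)\ge2$. If $d$ is regular, then $g_1,g_2$ are
  both nontrivial for some splitting $d=b+c$, in which $c$ is regular whenever $d$ is large. If
  $a$ is regular, then $g^1,g^2$ are both nontrivial for some splitting $a=a'+b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply a monomial in the $\tilde f_j$ to $u_b\otimes u_c$. As long as the first factor is $u_b$,
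an operator $\tilde f_j$ with $b_j=0$ acts on the second factor, while the first operator
$\tilde f_j$ with $b_j>0$ acts on the first factor. Also, all operators act on the first factor
if and only if the monomial does not kill $u_b$. This proves (1). It also proves (2), since
$g^1$ corresponds to the component of $u_b\otimes u$, and $g^2$ is trivial if and only if this
element is highest. For (3), take $c=0$ in (1) and $a=0$ in (2).

For (4), pick $i$ with $\varepsilon^*_i(u)>0$, and set $b_i=\varepsilon_i^*(u)-1$ and $b_j=1$ for
$j\ne i$. Then $\supp b$ meets $\supp\gamma$, because $\varepsilon_i^*(u)=\hgt(\gamma)\ge2$ when
$\supp\gamma=\{i\}$. Now apply (1). The second claim is proved in the same way, using
$\varepsilon_i$ and (2).
\end{proof}


\section{The Associator in Depth One}\label{sec:depth-one}

From now on, $\cC$ is a category of type $\fg$. In this Section, we fix $i\in I$ and determine
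the associator in depth $\alpha_i$. Write $\alpha=\alpha_i$, $\varpi=\varpi_i$, and
$\xi=2\varpi-\alpha$. A dominant weight $w$ lies \textbf{on the wall} if $w_i=0$. For example,
$\xi$ lies on the wall.

\subsection{The invariant $z_i$}
\

By~\eqref{eq:fusion}, if $k$ of the weights $a,b,\dots$ lie off the wall, then
$\dim H^\alpha_{a,b,\dots}=\max(k-1,0)$. This has the following consequence.

\begin{lemma}\label{lem:wall}
Let $X$ be a tensor product of simple objects, with at most one highest weight off the wall.
If $G,G'\colon X\to X'$ agree on the Cartan summand, then $1\otimes G\otimes1$ and
$1\otimes G'\otimes1$ agree on all vectors of depth $0$ or $\alpha$ in any tensor product of
simple objects that contains $X$ as a block.
\end{lemma}

\begin{proof}
All other summands of $X$ have depth $\delta\not\le\alpha$.
\end{proof}

In particular, if $a$ or $b$ is on the wall, then $\sigma_{a,b}=\iota_{b,a}p_{a,b}$ induces
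bijections in depths $0$ and $\alpha$.

Fix a nonzero $\tau\in H^\alpha_{\varpi,\varpi}$, with dual covector $\tau^*$. Set
$Z_+=(1\otimes\tau^*)(\tau\otimes1)$ and $Z_-=(\tau^*\otimes1)(1\otimes\tau)$, and define scalars
by
\[
  Z_+\iota_{\xi,\varpi}=z_+\iota_{\varpi,\xi},\qquad
  Z_-\iota_{\varpi,\xi}=z_-\iota_{\xi,\varpi},\qquad z_i=z_+z_- .
\]
The number $z_i$ does not depend on any choices. It is unchanged if the arrows or the tensor
product of $\cC$ are reversed.

\begin{lemma}\label{lem:zpm}
We have $z_+=0$ if and only if $z_-=0$.
\end{lemma}

\begin{proof}
On $V_\varpi\otimes V_\xi\otimes V_\varpi$, we have
\[
  (\tau^*\otimes1)(1\otimes Z_+)=(\tau^*\otimes\tau^*)(1\otimes\tau\otimes1)
  =(1\otimes\tau^*)(Z_-\otimes1).
\]
On the line $H^\alpha_{\varpi,\xi,\varpi}$, Lemma~\ref{lem:wall} allows us to replace $Z_\pm$ by
$z_\pm\sigma$. So the two outer terms are $z_+$ and $z_-$ times isomorphisms onto $H^0_{\xi,\xi}$.
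\end{proof}

\subsection{The Cartan cocycle}
\

Define $\Gamma$ by
$(\iota_{a,b}\otimes1)\iota_{a+b,c}=\Gamma(a,b,c)(1\otimes\iota_{b,c})\iota_{a,b+c}$. This is a
$3$-cocycle on the monoid $P^+$. Let $A$ be its alternation over the six permutations of the
arguments. For a lattice $2P\subset\Lambda\subset P$, set $\Lambda^+=\Lambda\cap P^+$. It is
standard that
$H^3(\Lambda^+,\BC^\times)=H^3(\Lambda,\BC^\times)\simeq\Hom(\wedge^3\Lambda,\BC^\times)$ via
alternation, see~\cite[Chapter~X]{CE}. Thus $A$ extends to a character of $\wedge^3P$. If $A$ is
trivial on $\Lambda$, then we can rescale the $\iota$'s so that they are \textbf{coassociative on
$\Lambda^+$}, meaning that $\Gamma=1$ and $\iota_{0,a}=\iota_{a,0}=1$ there.

\begin{prop}\label{prop:cocycle}
We have $A^2=1$. If $z_i\ne0$, then $A(\alpha_i,\cdot,\cdot)=1$. If $z_i\ne0$ for all $i$, then
$A=1$.
\end{prop}

\begin{proof}
Fix $w$ on the wall. For a vector $h$ of depth $0$ or $\alpha$ in $V_a\otimes\dots\otimes V_c$,
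define $\Sigma h$ by moving $V_w$ across all the factors:
\[
  (\Sigma h\otimes1)\iota=\sigma_{w,c}\cdots\sigma_{w,a}(1\otimes h)\iota .
\]
By the dimension count above, $\Sigma$ is a well-defined invertible operator. By
Lemma~\ref{lem:wall}, it sends $(f\otimes1)g$ to $(\Sigma f\otimes1)\Sigma g$, and
$(1\otimes f)g$ to $(1\otimes\Sigma f)\Sigma g$. Let $k(a,b)$ and $l(a,b)$ be its eigenvalues on
the lines $H^0_{a,b}$ and $H^\alpha_{a,b}$. We have
$k(a,b)=\Gamma(w,a,b)^{-1}\Gamma(a,w,b)\Gamma(a,b,w)^{-1}$, so that $k(b,a)/k(a,b)=A(w,a,b)$.

Let $w'$ be on the wall. Comparing the left and right vectors in the three lines
$H^\alpha_{w',\varpi,\varpi}$, $H^\alpha_{\varpi,w',\varpi}$, $H^\alpha_{\varpi,\varpi,w'}$, we get
\begin{align*}
  l(\varpi,\varpi)\,k(w',\xi)&=k(w',\varpi)\,l(w'+\varpi,\varpi),\\
  k(\varpi,w')\,l(\varpi+w',\varpi)&=k(w',\varpi)\,l(\varpi,w'+\varpi),\\
  k(\varpi,w')\,l(\varpi,\varpi+w')&=l(\varpi,\varpi)\,k(\xi,w').
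\end{align*}
The product of these equalities gives $A(w,w',\xi)=A(w,w',\varpi)^2$, that is,
$A(\alpha,w,w')=1$. Hence $A(\alpha,\varpi,w)^2=A(\alpha,\alpha+\xi,w)=1$, and so
$A(\alpha,\cdot,\cdot)^2=1$.

If $z_+\ne0$, then the eigenvector $(\tau\otimes1)\iota$ has a nonzero coordinate along
$(1\otimes\tau)\iota$ in the eigenbasis of right vectors. Thus $k(\xi,\varpi)=k(\varpi,\xi)$,
which means that $A(\alpha,\varpi,w)=1$. So $A(\alpha,\cdot,\cdot)=1$ in this case.

The remaining claims follow from $\wedge^3(P/Q)=0$, which holds since $P/Q$ is generated by at
most two elements.
\end{proof}

\subsection{The normal form}
\

Choose nonzero $\tau_{a,b}\in H^\alpha_{a,b}$ for all $a,b$ off the wall. For $a,b,c$ off the
wall, the plane $H^\alpha_{a,b,c}$ has the left basis and the right basis
\[
  \tau^{12}=(\tau_{a,b}\otimes1)\iota,\quad\tau^{12,3}=(\iota\otimes1)\tau_{a+b,c}
  \qquad\text{and}\qquad
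  \tau^{1,23}=(1\otimes\iota)\tau_{a,b+c},\quad\tau^{23}=(1\otimes\tau_{b,c})\iota .
\]
For covectors $\pi_{a,b}$, we use the dual notation $\pi^{12}=p(\pi_{a,b}\otimes1)$, and so on.

\begin{prop}\label{prop:normal-form}
(1) If $z_i=0$, then $\tau^{12}\sim\tau^{1,23}$ and $\tau^{12,3}\sim\tau^{23}$.

\noindent
(2) Let $z_i\ne0$, and let the $\iota$'s be coassociative on $\Lambda^+$, where
$\varpi,\alpha\in\Lambda$. Then there are an $i$-pair with $z_i=r_is_i/(r_i+s_i)^2$ and a choice
of the $\tau_{a,b}$ such that, for all $a,b,c\in\Lambda^+$ off the wall,
\begin{equation}\label{eq:nf-tau}
  \tau^{12}=\tau^{1,23}+X\tau^{23},\qquad\tau^{12,3}=\tau^{1,23}+Y\tau^{23},\qquad\text{where}\quad
  X=-\frac{\psi(b)[a][c]}{[b][b+c]},\quad Y=\frac{[a+b+c]}{[b+c]} .
\end{equation}
Moreover, the covectors normalized by $\pi_{a,b}\tau_{a,b}=-\frac{[a][a+b]}{\psi(a)[b]}$ satisfy
\begin{equation}\label{eq:nf-pi}
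  \pi^{12}=\pi^{1,23}+\psi(a)^{-1}X\pi^{23},\qquad\pi^{12,3}=\pi^{1,23}+\psi(a)^{-1}Y\pi^{23}.
\end{equation}
\end{prop}

\begin{proof}
We embed all spaces into those attached to tensor powers of $V_\varpi$. The equalities in the
next three paragraphs are exact in case (2), and hold up to nonzero scalars in case (1).

For $w'$ on the wall and $a=n\varpi+w$ with $w$ on the wall, consider the step
\[
  V_{w'}\otimes V_a\longrightarrow V_{w'+a}\longrightarrow V_\varpi^{\otimes n}\otimes V_{w'+w},
\]
given by $p$ followed by iterated $\iota$'s. Performing such steps from left to right, we get
\[
  S^{w'}\colon V_{w'}\otimes V_a\otimes\dots\otimes V_c\longrightarrow
  V_\varpi^{\otimes N}\otimes V_{w'+w''},\qquad\text{where}\quad a+\dots+c=N\varpi+w''.
\]
Set $S=S^0$. Applying Lemma~\ref{lem:wall} to one step at a time, we see that on vectors of
depth $\alpha$ the map $S$ is injective, $S\circ(1\otimes\iota\otimes1)=S$, and
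$S^{w'}=S^{w'}\circ(1\otimes S)$.

For $0<k<N$, let $e_k$ be the vector obtained by applying $\tau$ to the iterated $\iota$ with
values in $V_\varpi^{\otimes(k-1)}\otimes V_\xi\otimes V_\varpi^{\otimes(N-k-1)}\otimes V_{w''}$.
Define the covector $e_k^*$ dually. Then
\begin{equation}\label{eq:gram}
  e_k^*e_k=1,\qquad e^*_{k+1}e_k=z_+,\qquad e^*_{k-1}e_k=z_-,\qquad
  e_l^*e_k=0\ \text{ for } |k-l|\ge2 .
\end{equation}
Since $\tau^*\iota=0$, we also have $e_k^*S\tau_{a,b}=0$ for $k\neq a_i$.

Under $S$, adding a factor on the right, $h\mapsto(h\otimes1)\iota$, becomes $e_k\mapsto e_k$.
Adding a factor $V_{n\varpi+w}$ on the left, $h\mapsto(1\otimes h)\iota$, becomes
$e_k\mapsto\theta(w)e_{k+n}$. Here $\theta(w)$ is the eigenvalue on $\tau$ of the operator
$\Sigma$ from the previous proof. Indeed, by $S^w=S^w\circ(1\otimes S)$, we only have to move
$V_w$ across $e_k$. Adding two factors in turn shows that $\theta$ is multiplicative.

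In case (1), the matrix~\eqref{eq:gram} is diagonal by Lemma~\ref{lem:zpm}. So the $e_k$ form a
basis, and $S\tau_{a,b}\sim e_{a_i}$. Hence $S\tau^{12}\sim e_{a_i}\sim S\tau^{1,23}$ and
$S\tau^{12,3}\sim e_{a_i+b_i}\sim S\tau^{23}$.

In case (2), suppose that $\sum_{k\le l}h_ke_k=0$. Adding $V_\varpi$ on the right and applying
$e_{l+1}^*$ gives $h_l=0$. So the $e_k$ form a basis, and dually so do the $e_k^*$. Thus the
matrix~\eqref{eq:gram} is invertible. Let $r,s$ be the roots of $z_-x^2+x+z_+$, so that
$z_i=rs/(r+s)^2$. The sequence $h_k=[k]_{r,s}$ solves $z_+h_{k-1}+h_k+z_-h_{k+1}=0$. So
invertibility gives $[N]_{r,s}\ne0$ for all $N\ge1$. Extending $\theta$ to a character of
$\{\mu\in P\,|\,\mu_i=0\}$, we get the $i$-pair
\[
  \chi(n\varpi+w)=r^n\theta(w)^{-1},\qquad\chi'(n\varpi+w)=s^n\theta(w)^{-1}.
\]
The coordinates of $S\tau_{a,b}$ satisfy the same recurrence at all $k\ne a_i$. Hence we may
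normalize $\tau_{a,b}$ by
\[
  S\tau_{a,b}=\sum_{k\le a_i}[k]_{r,s}\,e_k+
  \frac{[a_i]_{r,s}}{[-b_i]_{r,s}}\sum_{k>a_i}[k-a_i-b_i]_{r,s}\,e_k .
\]
The coefficient of $e_1$ is $1$ in $S\tau^{12},S\tau^{12,3},S\tau^{1,23}$, and is $0$ in
$S\tau^{23}$. So~\eqref{eq:nf-tau} holds for some scalars $X,Y$. Comparing the coefficients of
$e_{N-1}$, with $a=a_i\varpi+w$, we find
\[
  0=\frac{[a_i]_{r,s}}{[-b_i-c_i]_{r,s}}+X\theta(w)\frac{[b_i]_{r,s}}{[-c_i]_{r,s}},\qquad
  \frac{[a_i+b_i]_{r,s}}{[-c_i]_{r,s}}=
  \frac{[a_i]_{r,s}}{[-b_i-c_i]_{r,s}}+Y\theta(w)\frac{[b_i]_{r,s}}{[-c_i]_{r,s}} .
\]
By $[-n]_{r,s}=-(rs)^{-n}[n]_{r,s}$ and~\eqref{eq:id2}, this gives the stated values. Finally,
\eqref{eq:nf-pi} is checked by evaluating both sides on $\tau^{12}$ and $\tau^{12,3}$, using
\begin{equation}\label{eq:XY}
  X\cdot\pi_{b,c}\tau_{b,c}=[a]\qquad\text{and}\qquad Y-X=[a+b]/[b].
\end{equation}
\end{proof}


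\section{Chevalley Operators}\label{sec:chevalley}

In this Section, we attach operators $E_i,F_i$ to each $i$ with $z_i\ne0$, and use them to
compare different simple roots. We write $\tau_i,\pi_i$ for the vectors and covectors of
Proposition~\ref{prop:normal-form}, leaving the weights implicit. We write $\tau_i^*$ for the
covector dual to $\tau_i$.

\subsection{Construction}
\

Let the $\iota$'s be coassociative on $\Lambda^+$. Then $T_cT_b=T_{b+c}$, and we define
\[
  \Omega(V)=\bigoplus_{\mu\in\Lambda}\Omega(V)_\mu,\qquad
  \Omega(V)_\mu=\varinjlim_{\lambda\in\Lambda^+}\Omega_\lambda(V)_\mu .
\]
The bound~\eqref{eq:bound} holds for $\Omega(V)_\mu$. For $a\in\Lambda^+$, the vectors
$\iota_{a,\lambda}$ define a nonzero element $v_a\in\Omega(V_a)_a$.

\begin{prop}\label{prop:EF}
For each $i$ with $z_i\ne0$ and $\varpi_i,\alpha_i\in\Lambda$, the maps $O_{\iota,\pi_i}$ and
$O_{\tau_i,p}$ induce operators $E_i$ and $F_i$ on $\Omega(V)$. They are natural in $V$ and
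satisfy~\eqref{eq:EF}.
\end{prop}

\begin{proof}
By~\eqref{eq:nf-tau} and~\eqref{eq:nf-pi}, we have $\tau_i\cdot\iota=\tau_i=\iota\cdot\tau_i$ and
$\pi_i\cdot p=\pi_i=p\cdot\pi_i$ for weights off the wall. By~\eqref{eq:composition}, the two
maps therefore pass to the limit, and the result does not depend on $\nu$.

Now compute $E_iF_j$ and $F_jE_i$ on $\Omega_\lambda(V)_\mu$ by~\eqref{eq:composition}, with
$\lambda,b,c$ large. In both cases, the first term is $O_{\tau_j,\pi_i}$. If $i\neq j$, there are
no other terms. If $i=j$, there is one more term, a multiple of $T_{b+c-\alpha_i}$. It comes
from $\tau^{12},\pi^{12,3}$ for $E_iF_i$, and from $\tau^{12,3},\pi^{12}$ for $F_iE_i$. Here the
vectors belong to the triple $(\lambda+\mu,b,c)$, and the covectors to $(\lambda,b,c)$. By
\eqref{eq:XY} and~\eqref{eq:id2}, the difference of the two coefficients is
\[
  \frac{[\lambda+\mu]_i[\lambda+b+c]_i-[\lambda]_i[\lambda+\mu+b+c]_i}{\psi_i(\lambda)[b+c]_i}
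  =[\mu]_i . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sl2}
For $i$ as in Proposition~\ref{prop:EF}, we have $\chi_i(\alpha_i)=t_i$. If
$0\ne x\in\Omega(V)_\mu$ and $E_ix=0$, then $\mu_i\ge0$ and $F_i^{\mu_i}x\ne0$.
\end{lemma}

\begin{proof}
For $v=v_{\varpi_i}$, we have $E_iv=F_i^2v=0$ by~\eqref{eq:bound}, and $E_iF_iv=v$. Computing
$E_iF_i^2v$, we get $1+[\varpi_i-\alpha_i]_i=0$. This means that
$\chi_i(2\varpi_i-\alpha_i)=r_is_i$, which is the first claim. It follows that
\[
  E_iF_i^{N+1}x=\sum_{l=0}^N[\mu-l\alpha_i]_i\,F_i^Nx
  =\chi_i(\mu-\mu_i\varpi_i)\,[N+1]_{r_i,s_i}[\mu_i-N]_{r_i,s_i}F_i^Nx .
\]
So the largest $N$ with $F_i^Nx\ne0$ equals $\mu_i$.
\end{proof}

\subsection{The dichotomy}
\

\begin{theorem}\label{thm:dichotomy}
The numbers $z_i$, $i\in I$, are either all zero or all nonzero.
\end{theorem}

\begin{proof}
Otherwise, $z_i\ne0=z_j$ for some adjacent $i,j$. By Proposition~\ref{prop:cocycle}, $A$ is
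trivial on $\Lambda=2P+\BZ\varpi_i+\BZ\alpha_i+\BZ\alpha_j$. So $E_i,F_i$ are defined for this
lattice. We shall use two facts.
\begin{itemize}[leftmargin=0.8cm]
\item[(a)] If $b_j,c_j>0$, then $(\iota\otimes1)\tau_j\sim(1\otimes\tau_j)\iota$ in
  $H^{\alpha_j}_{a,b,c}$ for every $a$, and dually for covectors. For $a_j>0$ this is
  Proposition~\ref{prop:normal-form}(1), and for $a_j=0$ the space is a line.
\item[(b)] If $b_i=0$, then the maps $H^{k\alpha_i}_{a+b,c}\to H^{k\alpha_i}_{a,b+c}$,
  $f\mapsto\iota\cdot f$, and $T_b\colon H^{k\alpha_i}_{a,c}\to H^{k\alpha_i}_{a,c+b}$ are
  bijective. Indeed, for the triples $(a,b,c)$ and $(a,c,b)$, each side
  of~\eqref{eq:two-decomp} reduces to a single summand.
\end{itemize}
Take $a=4\varpi_i$, $b=2\varpi_j$, $c=5\varpi_i$. The element $F_i^4v_a$ is nonzero by
Lemma~\ref{lem:sl2}, and it is represented by some $f_0\in H^{4\alpha_i}_{a,c}$. By (b), there is
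$f\in H^{4\alpha_i}_{a+b,c}$ with $\iota\cdot f=T_bf_0$. For regular $d\in\Lambda^+$, set
\[
  x_d=f\cdot\tau_j\in H^{4\alpha_i+\alpha_j}_{a+b,\,c+d}.
\]
By Proposition~\ref{prop:normal-form}(1), we have $T_{d'}x_d\sim x_{d+d'}$. Let
$x\in\Omega(V_{a+b})$ be the class of one of the $x_d$. The $i$-th coordinate of its weight is
$-4-(\alpha_j)_i<0$. We will show that $x\ne0$ and $E_ix=0$, contradicting Lemma~\ref{lem:sl2}.

Since $c_j=0$, the space $H^{\alpha_j}_{b,c,d}$ is a line, so
$\tau_j^*(1\otimes p)\sim\tau_j^*(p\otimes1)$ on it. Using this and then (a), we get
\[
  (1\otimes\tau_j^*)(\iota_{a,b}\otimes1)x_d\sim O_{\tau_j,\tau_j^*}(\iota\cdot f)
  =O_{\tau_j,\tau_j^*}T_bf_0\sim T_{b+d-\alpha_j}f_0\ne0 .
\]
Thus $x_d\ne0$ for all $d$, and so $x\ne0$.

By~\eqref{eq:composition}, $E_ix$ is represented by a multiple of $y=O_{\tau_j,\pi_i}(f)$, for some
large $\nu$. Split $\nu$ as $\varpi_i+(\nu-\varpi_i)$. Since $(\varpi_i)_j=0$, we have
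$\iota\cdot\tau_j\sim\tau_j$ for this splitting. So~\eqref{eq:composition} gives
$y\sim O_{\tau_j,p}(f')$, where
\[
  f'=O_{\iota,\pi_i}(f)\in H^{3\alpha_i}_{a+b,\,c+\varpi_i-\alpha_i}.
\]
The $j$-th coordinate of $c+\varpi_i-\alpha_i$ is positive. Hence $f'$ lies in the image of
$T_{\varpi_j}$, by (b). But $O_{\tau_j,p}T_{\varpi_j}=0$ by (a). Thus $y=0$, and $E_ix=0$.
\end{proof}

\subsection{Compatibility of the parameters}
\

Assume now that all $z_i\ne0$. By Proposition~\ref{prop:cocycle}, we may take $\Lambda=P$.

\begin{prop}\label{prop:Omega}
After swapping $\chi_i$ and $\chi'_i$ for some $i$, the family $\chi$ is compatible. The functor
$\Omega\colon\cC\to\cM(\chi)$ is an equivalence of linear categories with
$\Omega(V_a)\simeq L(a)$. For each $V$, the maps $\Omega_\lambda(V)_\mu\to\Omega(V)_\mu$ are
bijective for large $\lambda$.
\end{prop}

\begin{proof}
Let $i\ne j$, and set $x=\chi_j(\alpha_i)^{-1}$ and $x'=\chi_j'(\alpha_i)^{-1}$.

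Suppose that $i,j$ are not adjacent, and take $\lambda_i=\lambda_j=1$. The element
$(F_jF_i-xF_iF_j)v_\lambda$ is killed by $E_j$, and the $j$-th coordinate of its weight is $-1$.
So it vanishes, by Lemma~\ref{lem:sl2}. Applying $E_i$ gives
$[\lambda]_i=x[\lambda-\alpha_j]_i$, that is, $\chi_i(\alpha_j)=x=x'$.

Suppose that $i,j$ are adjacent, with $(\alpha_i)_j=-1$. For $\lambda_j=2$, consider
\[
  y=\big(F_j^2F_i-(x+x')F_jF_iF_j+xx'F_iF_j^2\big)v_\lambda .
\]
By~\eqref{eq:EF}, the coefficients of $F_jF_iv_\lambda$ and $F_iF_jv_\lambda$ in $E_jy$ are
\[
  [\lambda-\alpha_i]_j+[\lambda-\alpha_i-\alpha_j]_j-(x+x')[\lambda]_j\qquad\text{and}\qquad
  xx'[\lambda]_j-(x+x')[\lambda-\alpha_i-\alpha_j]_j .
\]
Both vanish, because $\chi_j(2\varpi_j-\alpha_j)=r_js_j$ and $[3]_{r,s}+rs=(r+s)^2$. As before,
we conclude that $y=0$. Applying $E_i$ and using $F_j^2v_\lambda\ne0$, we get
\[
  [\lambda]_i-(x+x')[\lambda-\alpha_j]_i+xx'[\lambda-2\alpha_j]_i=0 .
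\]
By~\eqref{eq:id2}, the pairs $([\lambda-\alpha_j]_i,[\lambda-2\alpha_j]_i)$ for $\lambda$ and for
$\lambda+\varpi_i$ are linearly independent. Comparison with~\eqref{eq:id3} therefore gives
\[
  \{\chi_i(\alpha_j),\chi_i'(\alpha_j)\}=\{\chi_j(\alpha_i)^{-1},\chi'_j(\alpha_i)^{-1}\}.
\]
Since the Dynkin diagram is a tree, swapping at one vertex after another
achieves~\eqref{eq:compatible}.

By Proposition~\ref{prop:twist}, $v_a$ generates a copy of $L(a)$ in $\Omega(V_a)$. The remaining
claims now follow from~\eqref{eq:bound}.
\end{proof}


\section{The Quantum Case}\label{sec:quantum}

In this Section, we assume that all $z_i\ne0$, and compare $\cC$ with $\cD=\cM(\chi)$ for the
family $\chi$ of Proposition~\ref{prop:Omega}.

Fix highest weight vectors $v_a\in L(a)$. In $\cD$, define $\iota$ and $\tau_i$ by sending the
highest weight vector to
\[
  v_a\otimes v_b\qquad\text{and}\qquad
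  F_iv_a\otimes v_b-\frac{\chi_i(b)[a]_i}{[b]_i}\,v_a\otimes F_iv_b ,
\]
respectively. By~\eqref{eq:id1} and~\eqref{eq:id2}, these morphisms satisfy~\eqref{eq:nf-tau}.
So Section~\ref{sec:chevalley} applies to $\cD$ with the same $\chi$, and gives a linear
equivalence $\Omega\colon\cD\to\cM(\chi)$. Choose a linear equivalence $\Psi\colon\cC\to\cD$
together with a natural identification $\Omega(V)=\Omega(\Psi V)$. Our goal is to make $\Psi$
monoidal.

\subsection{The associator for large weights}
\

Fix $\beta$, and call $\gamma$ \textbf{inner} if $0<\gamma<\beta$. Let
$\Phi^\beta_{a,b,c}[\gamma,\delta]$ be the block of~\eqref{eq:two-decomp} that maps the left
summand $\gamma$ to the right summand $\delta$. Thus $\Phi^\beta[\gamma,0]$ is the product
$f\otimes g\mapsto f\cdot g$, which is now associative.

Let $\mathbf i=(i_1,\dots,i_k)$ be a word of degree $\beta$, and let $a,b$ be large. Write $b$ as
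a sum of $k+1$ regular weights, and set
$x_{\mathbf i}=\iota\cdot\tau_{i_1}\cdots\tau_{i_k}\in H^\beta_{a,b}$. This vector represents
$F_{i_k}\cdots F_{i_1}v_a$. So the map $H^\beta_{a,b}\to L(a)_{a-\beta}$ is surjective, and hence
bijective by~\eqref{eq:bound}. In particular, $x_{\mathbf i}$ does not depend on the choices,
and
\begin{equation}\label{eq:words}
  x_{\mathbf i}\cdot x_{\mathbf j}=x_{\mathbf{ij}}.
\end{equation}
We identify the spaces $H^\beta_{a,b}$ of $\cC$ and $\cD$, for large $a,b$, by matching the
vectors $x_{\mathbf i}$.

\begin{lemma}\label{lem:generation}
For large $a,b,c$, the blocks $\Phi^\beta[0,0]$, $\Phi^\beta[\beta,0]$, $\Phi^\beta[0,\beta]$ are
bijective. If $\hgt(\beta)\ge2$, then the blocks $\Phi^\beta[\gamma,0]$ with $\gamma$ inner are
jointly surjective, and the blocks $\Phi^\beta[0,\delta]$ with $\delta$ inner are jointly
injective.
\end{lemma}

\begin{proof}
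For large weights, $\dim H^\beta_{a,b}$ depends only on $\beta$. So the claims about the blocks
$\Phi^\beta[\gamma,0]$ follow from~\eqref{eq:words}. Reversing both the arrows and the tensor
product of $\cC$ replaces $\Phi^\beta_{a,b,c}[\gamma,\delta]$ by the transpose of
$\Phi^\beta_{c,b,a}[\delta,\gamma]$. This gives the other claims.
\end{proof}

\begin{prop}\label{prop:stable}
For each $\beta$, the blocks $\Phi^\beta_{a,b,c}[\gamma,\delta]$ of $\cC$ and $\cD$ agree for all
large $a,b,c$.
\end{prop}

\begin{proof}
We use induction on $\hgt(\beta)$. For $\hgt(\beta)\le1$, the claim holds by coassociativity
and~\eqref{eq:nf-tau}. Let $\hgt(\beta)\ge2$. The blocks $\Phi^\beta[\gamma,0]$ agree
by~\eqref{eq:words}. The pentagon axiom for $V_a\otimes V_b\otimes V_c\otimes V_d$ reads
\begin{equation*}
  \Phi^{\beta-\delta}_{a,b,c+d-\delta}[\gamma,\zeta-\delta]\;
  \Phi^{\beta-\gamma}_{a+b-\gamma,c,d}[\rho-\gamma,\delta]
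  =\sum_{\eta\le\rho,\zeta}\Phi^\zeta_{b,c,d}[\eta,\delta]\;
  \Phi^{\beta-\eta}_{a,b+c-\eta,d}[\rho-\eta,\zeta-\eta]\;\Phi^\rho_{a,b,c}[\gamma,\eta].
\end{equation*}
Here $\gamma,\rho$ are the depths in the first two and the first three factors, and
$\delta,\zeta$ are the depths in the last two and the last three factors. The left side is zero
unless $\gamma+\delta\le\beta$. We determine the remaining blocks in the following order:
\[
\begin{array}{c|l|l}
  & \text{block} & \text{instances of the pentagon}\\ \hline
  1 & \Phi^\beta[\rho,\zeta],\ \ \rho,\zeta\text{ inner} & \gamma=\rho,\ \ \delta=\zeta\\
  2 & \Phi^\beta[0,\zeta],\ \ \zeta\text{ inner} & \gamma=\delta=0,\ \text{ all inner }\rho\\
  3 & \Phi^\beta[\rho,\beta],\ \ \rho\text{ inner} & \gamma=\rho,\ \ \zeta=\beta,\ \text{ all inner }\delta\\
  4 & \Phi^\beta[\beta,\zeta],\ \ \zeta\text{ inner} & \rho=\beta,\ \ \delta=\zeta,\ \text{ all inner }\gamma\\
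  5 & \Phi^\beta[0,\beta] & \gamma=\delta=0,\ \ \zeta=\beta,\ \text{ all inner }\rho\\
  6 & \Phi^\beta[\beta,\beta] & \rho=\zeta=\beta,\ \text{ all inner }\gamma,\delta
\end{array}
\]
In rows 2 and 5, the unknown block is the first factor of the left side. In the other rows, it
is the middle factor of the term $\eta=0$. Every other block in the equation has smaller depth,
or has the form $\Phi^\beta[\,\cdot\,,0]$, or belongs to an earlier row. By
Lemma~\ref{lem:generation}, the factors to the right of the unknown block are jointly
surjective, and those to its left are jointly injective. So the unknown block is the same in
$\cC$ and $\cD$. This covers all large weights, since a large weight is a sum of two large
weights.
\end{proof}

\subsection{The tensor structure}
\

For large $\lambda$, we identify $\Omega_\lambda(V)=\Omega(V)=\Omega_\lambda(\Psi V)$.

\begin{lemma}\label{lem:operations}
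Fix $V,\beta,\gamma$. For large $\lambda,\nu$, the operators $O_{g,m}$ with $g$ of depth $\beta$
and $m$ of depth $\gamma$ are the same for $V$ and for $\Psi V$.
\end{lemma}

\begin{proof}
We use induction on $\hgt(\beta+\gamma)$. If it is at most $1$, then the operators are multiples
of $1$, $F_i$ or $E_i$. Otherwise, write $\nu=b+c$ with $b,c$ large. By
Lemma~\ref{lem:generation} for $\cC$ and $\cC^{\op}$, we may assume that $g=g_1\cdot g_2$ and
$m=m_1\cdot m_2$, where both pairs $(g_k,m_k)$ have smaller total height. Indeed, if
$\beta,\gamma\ne0$, we take $g_2=\iota$ and $m_1=p$; otherwise we use joint surjectivity. Now
\eqref{eq:composition} expresses $O_{g,m}$ through operators of smaller height. Their
subscripts agree in $\cC$ and $\cD$, by Proposition~\ref{prop:stable}.
\end{proof}

\begin{theorem}\label{thm:quantum}
If all $z_i\ne0$, then $\cC$ is monoidally equivalent to $\cM(\chi)$.
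\end{theorem}

\begin{proof}
Let $V,W\in\cC$, and let $\lambda$ be large. By semisimplicity, there is an isomorphism
\[
  J_\lambda\colon\Omega(V)\otimes\Omega(W)\to\Omega(V\otimes W),\qquad
  f\otimes f'\mapsto(1\otimes f')f\quad\text{for }
  f'\in\Omega_\lambda(W)_{\mu'},\ f\in\Omega_{\lambda+\mu'}(V)_\mu ,
\]
which is natural in $V$ and $W$. Decomposing the identity of $V_{\lambda+\mu'}\otimes V_\nu$, we
get, for $m$ of depth $\gamma$,
\begin{equation}\label{eq:coproduct}
  O_{g,m}J_\lambda(f\otimes f')=\sum_\delta\sum_h
  J_{\lambda+\nu-\gamma}\big(O_{g,h^*}(f)\otimes O_{h,m}(f')\big),
\end{equation}
where $h$ runs over a basis of $H^\delta_{\lambda+\mu',\nu}$. The depths $\delta$ that contribute
are bounded independently of $\lambda,\nu$, because $\Omega(W)$ has finitely many weights.

Let $J'_\lambda$ be the same map for $\Psi V,\Psi W\in\cD$, and set
\[
  G_\lambda=J'_\lambda J_\lambda^{-1}\colon\Omega(\Psi(V\otimes W))\to\Omega(\Psi V\otimes\Psi W).
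\]
By~\eqref{eq:coproduct} and Lemma~\ref{lem:operations}, we have
$O_{g,m}G_\lambda=G_{\lambda+\nu-\gamma}O_{g,m}$ for large $\lambda,\nu$. Taking
$(g,m)=(\iota,p)$, we see that $G_\lambda$ does not depend on large $\lambda$. Taking
$(\tau_i,p)$ and $(\iota,\pi_i)$, we see that it commutes with $F_i$ and $E_i$. So it comes from
a natural isomorphism $\Psi(V\otimes W)\to\Psi V\otimes\Psi W$.

Finally, for $f''$ of weight $\mu''$, we have
\[
  J_\lambda\big(J_{\lambda+\mu''}(f\otimes f')\otimes f''\big)
  =J_\lambda\big(f\otimes J_\lambda(f'\otimes f'')\big),
\]
and likewise for $J'$. Hence these isomorphisms are compatible with the associators.
\end{proof}


\section{The Crystal Case}\label{sec:crystal}

In this Section, we assume that all $z_i=0$. The previous method no longer applies, because the
products in Lemma~\ref{lem:generation} with inner $\gamma$ vanish in $\Crys(\fg)$ for large
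weights. We therefore work with all weights at once.

\begin{theorem}\label{thm:crystal}
If all $z_i=0$, then $\cC$ is a twist of $\Crys(\fg)$.
\end{theorem}

We construct the bases of Definition~\ref{def:crystal} by induction on the depth. In depths of
height at most $1$, any choice works: in dimension two this is
Proposition~\ref{prop:normal-form}(1), and in dimension one there is nothing to prove. So we fix
$\beta$ with $\hgt(\beta)\ge2$, and assume that the bases have been chosen in all depths
$<\beta$, with the required property in those depths. Basis covectors are the elements of the
dual bases. The category $\cC^{\op}$ satisfies the same hypothesis, so every statement below has
a \textbf{dual} version.

In depths $<\beta$, Lemma~\ref{lem:split} holds in $\cC$ with $\sim$ in place of equalities. We
use its notation for covectors as well:
\[
  m(1\otimes p)\sim m_2(m_1\otimes1),\qquad m(p\otimes1)\sim m^2(1\otimes m^1).
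\]
In $\Crys(\fg)$, a vector composed of basis vectors and covectors is either zero or a basis
vector. We say that the same expression in $\cC$ is \textbf{as predicted} if it is zero in the
first case, and a nonzero multiple of the basis vector with the same index in the second case.
Scalars are treated likewise. Each rewriting below is valid both in $\cC$ and in $\Crys(\fg)$, so
it preserves this property.

\subsection{Entries between inner summands}
\

Let $f\in H^\rho_{a,b}$ and $g\in H^{\gamma}_{a+b-\rho,c}$ be basis vectors, and let
$m\in(H^\zeta_{b,c})^*$ be a basis covector. We call $\rho+\gamma$ the \textbf{total depth} of
$O_{g,m}(f)$. If it is $<\beta$, then $O_{g,m}(f)$ is as predicted, by the induction hypothesis.

\begin{lemma}\label{lem:inner}
If $\rho+\gamma=\beta$ and $\rho,\zeta$ are inner, then $O_{g,m}(f)$ is as predicted.
\end{lemma}

\begin{proof}
\emph{Case 1: $b=b'+b''$, where $\supp b'$ meets $\supp\rho$ and $\supp b''$ meets $\supp\zeta$.}
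Insert $p_{b',b''}\iota_{b',b''}=1$, and split $f$ and $m$ accordingly. We get
\[
  O_{g,m}(f)\sim(1\otimes m^2)(f_1\otimes1)(1\otimes m^1)(f_2\otimes1)g=O_{g',m^2}(f_1),
  \qquad\text{where}\quad g'=O_{g,m^1}(f_2).
\]
By Lemma~\ref{lem:split}, $f_1$ and $m^1$ are nontrivial. So both operations have total depth
$<\beta$.

\emph{Case 2: there is no such splitting.} By Lemma~\ref{lem:split}(3), for some $j$ we then have
\[
  \supp\rho\cap\supp b=\supp\zeta\cap\supp b=\{j\},\qquad b_j=1 .
\]
For any splitting $c=c'+c''$, inserting $p_{c',c''}\iota_{c',c''}=1$ gives
\begin{equation}\label{eq:factor}
  O_{g,m}\sim O_{g_2,m_2}O_{g_1,m_1}.
\end{equation}
In particular, $T_dO_{g,m}\sim O_{g\cdot\iota,\,m\cdot p}$. The vector $O_{g,m}(f)$ has depth
$<\beta$, where $T_d$ is injective and preserves the indices of basis vectors. So we may assume
that $c$ is regular. Let $u$ be the index of $g$, and pick $i$ with $\varepsilon_i^*(u)>0$.

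If some $k\in\supp\zeta$ differs from $i$, take $c'=\varpi_k$. Then $m_1$ and $g_2$ are
nontrivial. So both operations in~\eqref{eq:factor} have total depth $<\beta$.

Otherwise, $\supp\zeta=\{j\}$ and $i=j$. Take $c''=c_j\varpi_j$. Then $m_1$ is trivial and $g_2$
is not. So $f'=O_{g_1,m_1}(f)$ is as predicted, and its depth $\rho'$ is inner. The weight
$b+c'$ is regular. Hence $O_{g_2,m_2}(f')$ is covered by Case~1, unless $\supp\rho'=\{j\}$.

Suppose finally that $\supp\rho'=\{j\}$. Then $g_1$ is trivial by Lemma~\ref{lem:split}(3), so
$\supp\beta=\{j\}$. Since $b_j=1$, this forces $\rho=\zeta=\alpha_j$. Now take $c'=\varpi_j$
instead. Then $g_1$ and $m_1$ both have depth $\alpha_j$. So $O_{g_1,m_1}(f)$ lies in
$H^{\alpha_j}_{a,\,b+\varpi_j-\alpha_j}$, and this space is zero.
\end{proof}

\subsection{Bases for a regular second weight}
\

A \textbf{product} is a vector $f\cdot g$ of depth $\beta$, where $f,g$ are nontrivial basis
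vectors. Its \textbf{prediction} is the value of the same expression in $\Crys(\fg)$. A
\textbf{test} is a covector $n(1\otimes m)(\iota\otimes1)$ of depth $\beta$, where $m,n$ are
nontrivial basis covectors.

\begin{lemma}\label{lem:pairing}
The value of a test on a product is as predicted.
\end{lemma}

\begin{proof}
In the above notation, this value is
\[
  n\big(1\otimes m(1\otimes p)\big)\big((\iota\otimes1)f\otimes1\big)g
  \ \sim\ n(1\otimes m_2)(1\otimes m_1f^1\otimes1)(f^2\otimes1)g .
\]
It is zero unless $m_1$ is dual to $f^1$. In that case, it is a nonzero multiple of
$n\,O_{g,m_2}(f^2)$. If $f^1$ is nontrivial, the total depth is $<\beta$. If $f^1$ is trivial,
Lemma~\ref{lem:inner} applies.
\end{proof}

\begin{prop}\label{prop:regular-basis}
For any $a$ and any regular $d$, the space $H^\beta_{a,d}$ has a basis
$\{x_u\}_{u\in B^\beta_{a,d}}$, consisting of products, with respect to which every product is as
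predicted. For any $\kappa$, we have
\begin{equation}\label{eq:left-ext}
  (1\otimes x_u)\iota\sim(\iota\otimes1)x_u\qquad\text{in}\quad H^\beta_{\kappa,a,d}.
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:split}(4), for each $u$ we can choose a product $x_u$ whose prediction has index
$u$.

Suppose first that $a$ is regular. The same lemma provides a test for each $u$. By
Lemma~\ref{lem:pairing}, the matrix of values of these tests on the $x_u$ is diagonal and
invertible. Its size is $|B^\beta_{a,d}|=\dim H^\beta_{a,d}$. So both families are bases, and
every other product is as predicted, again by Lemma~\ref{lem:pairing}.

Now let $a$ be arbitrary. Applying Lemma~\ref{lem:split}(2) to $g$ and then to $f$, we get
\[
  \big(1\otimes(f\cdot g)\big)\iota\sim(\iota\otimes1)(\hat f\cdot\hat g),
\]
where $\hat f,\hat g$ have the same indices as $f,g$, with the first weight increased by
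$\kappa$. Take $\kappa$ regular. The map $x\mapsto(1\otimes x)\iota$ is injective. So the claims
for $H^\beta_{a,d}$ follow from those for $H^\beta_{\kappa+a,d}$, by a dimension count. The
displayed formula also gives~\eqref{eq:left-ext}.
\end{proof}

Dually, we get a basis $\{y_u\}$ of $(H^\beta_{a,d})^*$ for regular $d$. We do not yet know that it
is dual to $\{x_u\}$. If $c$ is regular, then all right basis vectors of $H^\beta_{a,b,c}$ are now
defined, and so are the left basis vectors in the summands $\gamma<\beta$.

\begin{prop}\label{prop:left-right}
If $c$ is large, then each left basis vector of $H^\beta_{a,b,c}$ with $\gamma<\beta$ is
proportional to the right basis vector with the same index. For inner $\gamma$, it suffices that
$c$ is regular.
\end{prop}

\begin{proof}
Let $\gamma$ be inner, and consider the components of $(f\otimes1)g$ in the right summands
$\delta$. For inner $\delta$, they are as predicted by Lemma~\ref{lem:inner}. For $\delta=0$, the
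component is the product $f\cdot g$, which is as predicted. For $\delta=\beta$, the component
vanishes, because $p(1\otimes y_u)\sim y_u(p\otimes1)$ by the dual of~\eqref{eq:left-ext}.

Let $\gamma=0$. By Lemma~\ref{lem:split}(4), we have $x_u\sim f\cdot g$ in $H^\beta_{a+b,c}$, for a
splitting $c=c'+c''$ with $c''$ regular. Then
\[
  (\iota_{a,b}\otimes1)x_u\sim(1\otimes1\otimes p)(1\otimes f^1\otimes1)(f^2\otimes1)g .
\]
If $f^1$ is nontrivial, the left vector $(f^2\otimes1)g$ has depth $<\beta$. Otherwise, it is
covered by the previous paragraph. In both cases, it is proportional to the predicted right
basis vector $(1\otimes h)h'$, and $h$ has depth $<\beta$. Therefore
\[
  (\iota\otimes1)x_u\sim\big(1\otimes(f^1\cdot h)\big)h'.
\]
Here $f^1\cdot h$ either has depth $<\beta$ or is a product. So it is as predicted.
\end{proof}

\begin{cor}\label{cor:dual}
For any $a$ and large $d$, we have $y_{u'}x_u\ne0$ if and only if $u'=u$.
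\end{cor}

\begin{proof}
By~\eqref{eq:left-ext} and its dual, we may assume that $a$ is regular. By
Lemma~\ref{lem:split}(4) and Proposition~\ref{prop:left-right}, there is a splitting of $a$ for
which $(\iota\otimes1)x_u\sim(1\otimes h)h'$, with $h,h'$ nontrivial. Thus
$x_u\sim(p\otimes1)(1\otimes h)h'$ is a test for $\cC^{\op}$, while $y_u$ is a product for
$\cC^{\op}$. Now apply the dual of Lemma~\ref{lem:pairing}.
\end{proof}

\subsection{Arbitrary weights}
\

\begin{proof}[Proof of Theorem~\ref{thm:crystal}]
Let $a,b$ be arbitrary, and let $c$ be large. The left summand $\gamma=\beta$ of $H^\beta_{a,b,c}$
is the common kernel of the left covectors with $\gamma<\beta$. By the dual of
Proposition~\ref{prop:left-right} and by Corollary~\ref{cor:dual}, it is therefore spanned by
the right basis vectors with the remaining indices $u_a\otimes u\otimes u_c$, where
$u\in B^\beta_{a,b}$. So $H^\beta_{a,b}$ has a basis $\{x_u\}$ such that
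\begin{equation}\label{eq:right-ext}
  (x_u\otimes1)\iota\sim(1\otimes\iota)x_u\qquad\text{in}\quad H^\beta_{a,b,c}.
\end{equation}
In particular, $T_c$ is injective on $H^\beta_{a,b}$, and $T_cx_u\sim x_u$. The bases of
Proposition~\ref{prop:regular-basis} satisfy $T_dx_u\sim x_u$ for all $d$, because
$T_d(f\cdot g)\sim f\cdot(g\cdot\iota)$. Hence, up to scalars, the new basis does not depend on
$c$, and it agrees with the old one when $b$ is regular.

We now have bases in depth $\beta$ for all weights. By Proposition~\ref{prop:left-right}
and~\eqref{eq:right-ext}, they have the required property in $H^\beta_{a,b,c}$ whenever $c$ is
large. For arbitrary $c$, take $d$ large and consider
\[
  T_d\colon H^\beta_{a,b,c}\to H^\beta_{a,b,c+d},\qquad
  h\mapsto(1\otimes1\otimes p)(h\otimes1)\iota .
\]
It sends $(f\otimes1)g$ to $(f\otimes1)T_dg$. By~\eqref{eq:right-ext} and
Lemma~\ref{lem:split}(1), it sends $(1\otimes f)g$ to a nonzero multiple of
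$(1\otimes T_df)T_dg$. So it is injective, and on the indices of both the left and the right
basis it acts by $u_a\otimes u\otimes u'\mapsto u_a\otimes u\otimes(u'\otimes u_d)$. Thus the
property for $c+d$ implies the property for $c$. This completes the induction.
\end{proof}


\section{Classification of Categories of Type $\fg$}\label{sec:main}

In this Section, we combine the above results.

\begin{theorem}\label{thm:main}
Let $\fg$ be a complex simple Lie algebra, and let $\cC$ be a category of type $\fg$. Exactly one
of the following holds.
\begin{enumerate}
\item There are monoidal equivalences $\cC\simeq\cM(\chi)\simeq\Rep_q(\fg)^\phi$ that send $V_a$
  to $L(a)$, for some compatible $\chi$, some $\phi\in Z^3(P/Q,\BC^\times)$, and some $q$ that
  equals $1$ or is not a root of unity. In this case $z_i=(q_i+q_i^{-1})^{-2}$, so $q^2$ is
  determined up to inversion.
\item The category $\cC$ is a twist of $\Crys(\fg)$. In this case $z_i=0$ for all $i$.
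\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:dichotomy}, the $z_i$ are all nonzero or all zero. In the first case, apply
Theorem~\ref{thm:quantum} and Proposition~\ref{prop:twist}. The value of $z_i$ is given by
Proposition~\ref{prop:normal-form}(2). In the second case, apply Theorem~\ref{thm:crystal}.
The two cases exclude each other, because the coefficient of $\tau^{23}$ in $\tau^{12}$ is
nonzero in $\cM(\chi)$ and zero in a twist of $\Crys(\fg)$.
\end{proof}

For $\fg=\ssl_n$ and rigid $\cC$, the next statement is due to Kazhdan and Wenzl~\cite{KW}.

\begin{cor}\label{cor:KW}
For a category $\cC$ of type $\fg$, the following are equivalent:
\begin{enumerate}
\item some $V_\lambda$ with $\lambda\ne0$ has a left or a right dual;
\item $\cC$ is rigid;
\item $\cC\simeq\Rep_q(\fg)^\phi$ for some $q$ and $\phi$ as above.
\end{enumerate}
\end{cor}

\begin{proof}
The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) are clear. Assume (1). Passing to
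$\cC^{\op}$ if necessary and decomposing the dual into simple objects, we find morphisms
$f\colon V_0\to V_\lambda\otimes V_\kappa$ and $m\colon V_\kappa\otimes V_\lambda\to V_0$ with
$(1\otimes m)(f\otimes1)\ne0$. Set $\beta=\lambda+\kappa\ne0$. Then the left summand
$\gamma=\beta$ of $H^\beta_{\lambda,\kappa,\lambda}$ is not contained in the right summand
$\delta=0$. By Lemma~\ref{lem:split}(1), this is impossible in a twist of $\Crys(\fg)$. So (3)
holds, by Theorem~\ref{thm:main}.
\end{proof}

We conclude by returning to the question raised in the Introduction. Let $\mathcal O(\chi)$ be
the Hopf algebra of matrix coefficients of the objects of $\cM(\chi)$. Explicit lists of the Hopf
algebras below are known for $\ssl_2$, see~\cite{B}, and for $\ssl_3$ with the classical
dimensions, see~\cite{O} and the discussion in~\cite{NY2}.

\begin{cor}\label{cor:Hopf}
Let $\mathcal H$ be a cosemisimple complex Hopf algebra whose comodules have the fusion rules of
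$\fg$. Then, for some compatible $\chi$, the comodule categories of $\mathcal H$ and
$\mathcal O(\chi)$ are monoidally equivalent. If, moreover, each simple comodule $V_a$ has
dimension $\dim L(a)$, then $\mathcal H$ is a twist of $\mathcal O(\chi)$ by a Hopf $2$-cocycle.
\end{cor}

\begin{proof}
Finite dimensional $\mathcal H$-comodules have duals. So the first claim follows from
Corollary~\ref{cor:KW} and Theorem~\ref{thm:main}. Under the assumption on dimensions, the two
resulting fiber functors on the semisimple category $\cM(\chi)$ are isomorphic as linear
functors. Their tensor structures then differ by a Hopf $2$-cocycle, and Tannakian
reconstruction gives the second claim.
\end{proof}


\end{document}
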